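\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\kf}{\mathfrak k}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title{Long time behavior of solutions to the Yang-Mills heat equation over $\R^3$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
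\maketitle

\begin{abstract}
We determine the behavior, as $t\uparrow\infty$, of the solution to the Yang-Mills
heat equation over $\R^3$ with an arbitrary initial value in the critical space
$\dot H_{1/2}$. After rescaling, the solution approaches a set of self-similar expanding
solutions, all of the same entropy. If the initial value is in $H_{1/2}$ it converges to
a single one. The limit is flat exactly when the action is finite at $t=\infty$, and this
happens for an open dense set of initial values. For a nonabelian structure group it does
not always happen: the limiting entropies form a discrete unbounded set. No smallness or
symmetry is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the fate of large solutions to the Yang-Mills heat equation over
$\R^3$ as $t\uparrow\infty$. Let $K$ be a compact connected Lie group and $\kf$ its Lie
algebra. For a time dependent $\kf$ valued 1-form $A(t)$ with curvature
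$B=dA+A\wedge A$, the equation is
\begin{equation}\label{ymh}
A'(t)=-d_{A(t)}^*B(t).
\end{equation}
It is invariant under gauge transformations and under the dilations
$A(t,x)\mapsto\lambda A(\lambda^2t,\lambda x)$. The dilations preserve the homogeneous
Sobolev norm $\dot H_{1/2}$ of the initial value. They also preserve the \emph{action}
\begin{equation}\label{action}
\frac12\int_0^\infty t^{-1/2}\|B(t)\|_2^2\,dt .
\end{equation}

Charalambous and Gross took up \eqref{ymh} as a tool for quantum field theory. The flow
smooths a connection gauge covariantly, and its solutions are meant to describe the
configuration space of connections modulo gauge transformations. They solved the
equation for data in $H_1$ \cite{CG1}, and Gross solved it for data in $H_{1/2}$
\cite{G}. In \cite{CG3} they showed, for small data, that the part of the action near
$t=0$ controls all time derivatives of the solution. The small time theory has since been
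extended to random data like the Gaussian free field \cite{CC,CCHS}. All of this concerns
the lower end of the integral \eqref{action}. A description of the configuration space
over $\R^3$ that does not single out a length scale needs the upper end as well. For
large data we know of no earlier result about it. The caloric gauge used by Oh \cite{Oh}
for large data over $\R^3$, for example, runs the flow only for a finite time.

In other settings the long time behavior is governed by static solutions. Over a closed
three-manifold the flow converges to a Yang-Mills connection, by a theorem of R{\aa}de
\cite{Ra}. In four dimensions it exists for all time \cite{Wa}. Over $\R^4$, Oh and
Tataru \cite{OT} showed that it either disperses or concentrates a static solution, whose
scale can behave in many ways \cite{SWZZ}. Over $\R^3$ every static solution of finite
energy is flat. One might therefore expect every solution to disperse, as global
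Navier-Stokes solutions with data in $\dot H_{1/2}$ do \cite{GIP}.

We will show that this expectation is right for generic data and wrong in general, and we
will identify what replaces it. The role of the static solutions is taken over by
self-similar solutions $t^{-1/2}\bar A(x/\sqrt t)$ whose curvature has Gaussian decay.
Their profiles, called expanders, are the critical points of the entropy
$\frac12\int e^{|y|^2/4}|B|^2dy$. Every solution with data in $\dot H_{1/2}$ approaches
the expanders of one entropy, and every solution with data in $H_{1/2}$ converges to one
expander. If $K$ is not abelian there are infinitely many inequivalent expanders. They
are forced by the topology of the configuration space, the same topology that prevents
global gauge fixing \cite{Sin}. In particular, there are smooth compactly supported
initial values whose action is infinite. On the other hand every nonflat expander is
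unstable, and generic solutions disperse.

The main difficulty is that the entropy is infinite for most initial values in
$H_{1/2}$. We will write the solution as a core plus a tail. The tail solves a covariant
heat equation from which the curvature term has been removed. It is therefore dominated
by a scalar heat flow, however large the core may be. The removed term is put into the
equation for the core. It is proportional to the curvature of the core, so the core keeps
its Gaussian decay and its entropy obeys a Gronwall inequality.

Several ingredients are borrowed. Splitting critical data into a small part and a better
part goes back to Calder\'on \cite{Cal} and is used in \cite{GIP}. The weight
$e^{|y|^2/4}$ is that of Escobedo and Kavian \cite{EK}, and our entropy is the expanding
counterpart of Hamilton's monotone quantity \cite{Ham}. Convergence to self-similar
profiles is known for the scalar semilinear heat equation \cite{Kaw} and for planar
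vorticity \cite{GW}. Gastel \cite{Ga} constructed equivariant self-similar solutions of
\eqref{ymh} in dimensions five to nine. Uniqueness of the limit is obtained by the method
of Simon \cite{Sim}, as in \cite{Ra}. Variations built from the curvature come from
\cite{BL,St}. The topological argument combines the radial holonomy of Atiyah and Jones
\cite{AJ} with an observation of Gromov \cite{Gro} about Lipschitz maps.

\section{Statement of Results}

\subsection{Notation.}

We realize $K$ as a group of unitary matrices and fix an $Ad$ invariant inner product on
$\kf$. Both 1-forms and 2-forms will be regarded as $\kf$ valued vector fields. Repeated
indices are summed. For a connection $A$ put $\n_j=\n^A_j=\p_j+\ad A_j$,
$\n^2=\n_j\n_j$ and
\[
(\curl v)_i=\epsilon_{ijk}\n_jv_k,\qquad \dv v=\n_jv_j,\qquad
[v\times w]_i=\epsilon_{ijk}[v_j,w_k].
\]
The last product is symmetric in $v$ and $w$. Define
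\[
B(A)_i=\epsilon_{ijk}\big(\p_jA_k+\tfrac12[A_j,A_k]\big),\qquad E(A)=-\curl B(A).
\]
Then $\dv B=0$, and \eqref{ymh} reads $A'=E(A)$. Gauge transformations act by
$A^g=g^{-1}Ag+g^{-1}dg$. The symbol $*$ stands for any bilinear product with constant
coefficients. Constants $c,c_1$ depend only on $K$ and its inner product. Constants $C$
may depend on the solution, but not on time.

The $L^p(\R^3)$ norm is written $\|\cdot\|_p$. The space $\dot H_{1/2}\subset L^3$ is the
completion of $C_c^\infty$ in the norm $\|(-\Delta)^{1/4}A\|_2$, and
$H_{1/2}=\dot H_{1/2}\cap L^2$. By $H_\infty$ we denote the smooth fields with all
derivatives of order $\ge0$ in $L^2$. Let
\[
\A=\{A\in\dot H_{1/2}:\ \p A\in H_\infty\},
\]
with its Fr\'echet topology. Elements of $\A$ are bounded, and so are their derivatives.

Throughout, $f(y)=|y|^2/4$. The inner product and norm of $L^2_f=L^2(e^fdy)$ are written
$(\cdot,\cdot)_f$ and $\|\cdot\|_f$.

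\subsection{Solutions and expanders.}

We need the following known facts.

\begin{theorem}\label{known}
\textup{(a)} \textup{(\cite{G})} Let $A_0\in\dot H_{1/2}$. The parabolic equation
$X'=E(X)+\n^X(\p_jX_j)$, $X(0)=A_0$, has a solution on some interval $[0,t_0]$,
$t_0\le1$, with $X(t)\in\A$ for $t>0$. The same $t_0$ serves in a neighborhood of $A_0$,
and there $X(t_0)\in\A$ depends continuously on $A_0$. If $A_0\in L^2$ then
$X(t_0)\in L^2$.

\textup{(b)} \textup{(\cite{Ra,CG1,Oh})} For each initial value in $\A$, equation
\eqref{ymh} has a unique solution in $C([0,\infty);\A)$. It depends continuously on the
initial value, $A(t)-A(0)\in H_\infty$, and $\|B(t)\|_2$ is nonincreasing.
\end{theorem}

Part (a) is stated in \cite{G} for $H_{1/2}$. It is proved by Picard iteration in the
norm $\sup_t t^{1/4}\|\p X(t)\|_2$, which uses only the homogeneous norm of $A_0$.
A solution as in (b) will be called a \emph{smooth solution}.

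\begin{definition}
The \emph{solution with initial value} $A_0\in\dot H_{1/2}$ is, for $t\ge t_0$, the
smooth solution with $A(t_0)=X(t_0)$.
\end{definition}

Different choices of $t_0$ give gauge equivalent solutions, by \eqref{remove} below. The
solution of \cite{G} is gauge equivalent to this one for $t\ge t_0$, and so is the smooth
solution starting from $A_0$ when $A_0\in\A$. The Main Theorem is gauge invariant.

\begin{definition}
The \emph{entropy} of a connection, and its negative gradient in $L^2_f$, are
\begin{equation}\label{defW}
\W(A)=\frac12\|B\|_f^2,\qquad V(A)=-e^{-f}\curl(e^fB)=E-\tfrac12\,y\times B .
\end{equation}
An \emph{expander} is a smooth connection $\bar A$ on $\R^3$ with $\W(\bar A)<\infty$ and
$V(\bar A)=0$. The set of entropies of expanders is denoted by $\Lambda$.
\end{definition}

Flat connections are the expanders of entropy zero. If an expander is put in the radial
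gauge $y\cdot\bar A=0$, then $t^{-1/2}\bar A(x/\sqrt t)$ solves \eqref{ymh}, by
\eqref{lie} below.

\subsection{The Main Theorem.}

We say that connections $A_n$ converge to $\bar A$ \emph{modulo gauge} if there are
smooth $g_n:\R^3\to K$ such that $A_n^{g_n}\to\bar A$ uniformly on $\R^3$, together with
all derivatives. For a solution $A(\cdot)$ put
\[
\hat A_t(y)=t^{1/2}A(t,t^{1/2}y).
\]

\begin{theorem}\label{main}
Let $A(\cdot)$ be the solution with initial value $A_0\in\dot H_{1/2}$.
\begin{enumerate}
\item[\textup{(a)}] There is a number $\ell=\ell(A_0)\in\Lambda$ such that every sequence
$t_n\to\infty$ has a subsequence along which $\hat A_{t_n}$ converges modulo gauge to an
expander of entropy $\ell$. Moreover $\|\n^kB(t)\|_\infty\le C_kt^{-1-k/2}$ for $t\ge1$
and $k\ge0$.
\item[\textup{(b)}] $\ell(A_0)=0$ if and only if
$\int_1^\infty t^{-1/2}\|B(t)\|_2^2\,dt<\infty$.
\item[\textup{(c)}] If $A_0\in H_{1/2}$ then $\hat A_t$ converges modulo gauge to a
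single expander $\bar A$ as $t\to\infty$, and
$t^{1/2}\|B(t)\|_2^2\to\|B(\bar A)\|_2^2$.
\item[\textup{(d)}] The initial values with $\ell=0$ form an open dense set, both in
$\dot H_{1/2}$ and in $H_{1/2}$.
\item[\textup{(e)}] $\Lambda$ has only finitely many points in each bounded interval. If
$K$ is not abelian then $\ell$ is unbounded on $C_c^\infty$. In particular $\Lambda$ is
infinite.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $A_0\in H_{1/2}$ exactly one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] $\|B(t)\|_2^2=O(t^{-1})$, and $A(t)$ converges in $L^3$ and uniformly
to a flat connection.
\item[\textup{(ii)}] $t^{1/2}\|B(t)\|_2^2$ has a positive limit, so that the action
diverges logarithmically at $t=\infty$.
\end{enumerate}
The first case holds on an open dense set. The second case occurs whenever $K$ is not
abelian.
\end{corollary}

The theorem and the corollary are proved in Section \ref{secproof}.

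\begin{remark}(The configuration space.)
The number $\ell$ depends only on the gauge class of the solution, and it is unchanged by
dilations and Euclidean motions. It therefore divides the configuration space over $\R^3$
into countably many strata, as the Yang-Mills flow does over a Riemann surface \cite{AB}.
In case (i) one can choose the gauge in which the flat limit is zero. This caloric gauge
is unique up to a constant element of $K$ and involves no length scale. Theorem
\ref{main} shows that it is available for generic large data, and that the exceptional
data are those attracted to nonflat expanders.
\end{remark}

\section{The core and the tail}

From now on a smooth solution is given its initial value at time $t=1$. A shift of time
changes $\hat A_t$ by a dilation whose factor tends to one. This does not affect our
statements, because the limits constructed below vanish at infinity together with their
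derivatives.

\subsection{Pointwise identities.}

\begin{lemma}
For a smooth connection $A$ and a smooth vector field $v$,
\begin{align}
B(A+v)&=B+\curl v+\tfrac12[v\times v],\label{Bexp}\\
\curl\curl v&=\n\dv v-\n^2v+[B\times v],\label{weitz}\\
E(A+v)&=E+\n^2v-\n\dv v-2[B\times v]+N_A(v),\label{Eexp}\\
A+y\cdot\p A&=-y\times B+\n(y\cdot A),\label{lie}
\end{align}
where $N_A(v)=v*\n v+v*v*v$. For time dependent $A$, $Y$, $\eta$ and $g$,
\begin{equation}\label{remove}
A'=Y+\n\eta\ \text{ and }\ g'=-\eta g\quad\text{imply}\quad (A^g)'=g^{-1}Yg .
\end{equation}
\end{lemma}

\begin{proof}
The definition of $B$ gives \eqref{Bexp}. The commutation relation
$[\n_i,\n_j]=\epsilon_{ijk}\ad B_k$ gives \eqref{weitz}. Applying
$-\curl-[v\times\cdot\,]$ to \eqref{Bexp} gives \eqref{Eexp}. For \eqref{lie}, add
$\n_i(y\cdot A)=A_i+y_j\p_iA_j+[A_i,y\cdot A]$ to
$-(y\times B)_i=y_j(\p_jA_i-\p_iA_j+[A_j,A_i])$. Finally
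$(A^g)'=g^{-1}A'g+\n^{A^g}(g^{-1}g')$.
\end{proof}

Along \eqref{ymh} we therefore have
\begin{equation}\label{Beq}
B'=\curl E=\n^2B-[B\times B].
\end{equation}
The next estimate is standard. It needs no smallness because the energy is subcritical in
three dimensions. Write $P_r=\{|x-x_0|<r\}\times(t_0-r^2,t_0]$.

\begin{lemma}\label{lemreg}
Suppose that $A$ is smooth and solves \eqref{ymh} on $P_r$, and that
$\Theta:=r^{-1}\int_{P_r}|B|^2\le\Theta_0$. Then
$|\n^kB|\le C(k,\Theta_0)\,\Theta^{1/2}r^{-2-k}$ on $P_{r/2}$.
\end{lemma}

\begin{proof}
Take $r=1$. For a cutoff $\phi$, equation \eqref{Beq} gives
\[
\frac d{dt}\int\phi^2|B|^2\le2\int(|\phi\phi'|+|\p\phi|^2)|B|^2 .
\]
Hence $B$ is bounded in $L^\infty_tL^2_x$ on a smaller cylinder. By \eqref{Beq} and
Kato's inequality, $(\p_t-\Delta)|B|\le c|B|^2$. The potential $c|B|$ is in
$L^\infty_tL^2_x$ and $2>3/2$, so Moser's iteration gives the case $k=0$. The remaining
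cases are the usual interior estimates for the covariant derivatives of \eqref{Beq}.
\end{proof}

\subsection{The tail.}

We measure the tail in the Lorentz space $L^{3,2}$, with the quasi-norm
\[
\|a\|_*^2=\int_0^\infty\big|\{|a|^2>\lambda\}\big|^{2/3}d\lambda .
\]
It is invariant under $a\mapsto\lambda a(\lambda\,\cdot)$ and under conjugation by gauge
functions. Convolution with an $L^1$ kernel is bounded on $L^{3,2}$ and on $L^{3/2,1}$,
and $\|a\|_3\le c\|a\|_*\le c\|a\|_{\dot H_{1/2}}$ by \cite{Pe}. For a set $S$ we have
$\|e^{t\Delta}1_S\|_\infty\le\min(1,|S|t^{-3/2})$. The layer cake formula therefore gives
\begin{equation}\label{lorentz}
\int_0^\infty\big\|e^{t\Delta}|a|^2\big\|_\infty dt\le3\|a\|_*^2 .
\end{equation}

\begin{proposition}\label{propsplit}
There is $\varepsilon_0>0$, depending only on $K$, with the following property. Let $A$
be any smooth solution on $[1,\infty)$ and let $a_1\in\A$ satisfy
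$\|a_1\|_*\le\varepsilon_0$. Then $A=\tilde A+a$, where $a(1)=a_1$,
$a-a_1\in C([1,\infty);H_\infty)$,
\begin{align}
a'&=\n^2a+a*\n a+a*a*a,\label{taileq}\\
\tilde A'&=\tilde E-2[\tilde B\times a]-\tilde\n\dv a .\label{coreeq}
\end{align}
Here a tilde refers to the connection $\tilde A$. Moreover
\begin{gather}
(\p_t-\Delta)|a|^2\le-|\n a|^2+c_1|a|^4,\label{scalar}\\
\int_1^\infty\|a\|_\infty^2dt\le c,\qquad t\|a(t)\|_\infty^2\to0,\qquad
\|a(t)\|_*\le c\|a_1\|_*,\label{tailbd}\\
\|\tilde B(t)\|_2\le c\|\tilde B(1)\|_2 .\label{coreen}
\end{gather}
If $a_1\in L^2$ then also
\begin{equation}\label{tailL2}
\|a(t)\|_\infty\le Ct^{-3/4},\qquad \int_1^\infty\|B-\tilde B\|_2^2\,dt\le c\|a_1\|_2^2 .
\end{equation}
\end{proposition}

We call $\tilde A$ the \emph{core} and $a$ the \emph{tail}.

\begin{proof}
Define $a$ by the equation
\[
a'=(\n^{A-a})^2a+N_{A-a}(a),\qquad a(1)=a_1 .
\]
Since $\n^{A-a}=\n-\ad a$, this is a semilinear parabolic equation of the form
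\eqref{taileq} with smooth bounded coefficients. It has a local solution with
$a-a_1\in H_\infty$. The nonlinearity is linear in $\n a$, so the solution continues as
long as it stays bounded. Apply \eqref{Eexp} to $E(A)=E(\tilde A+a)$ and subtract the
equation for $a$. This gives \eqref{coreeq}, since $\tilde\n_ja_j=\n_ja_j$.

No curvature appears in \eqref{taileq}. Hence
\[
(\p_t-\Delta)|a|^2\le-2|\n a|^2+c|a|^2|\n a|+c|a|^4,
\]
which gives \eqref{scalar}. Put $U=e^{(t-1)\Delta}|a_1|^2$ and $m(t)=\|U(t)\|_\infty$. By
\eqref{lorentz} we can choose $\varepsilon_0$ so that $c_1\int_1^\infty m\le1/2$. As in
\cite{We}, the function $(1-c_1\int_1^tm)^{-1}U$ is a supersolution of
$u'=\Delta u+c_1u^2$. Therefore
\[
|a|^2\le2U .
\]
So $a$ is global. Since $m$ is nonincreasing and integrable, \eqref{tailbd} follows.

The last term of \eqref{coreeq} is an infinitesimal gauge transformation. Hence
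\[
\frac d{dt}\frac12\|\tilde B\|_2^2
=-\|\tilde E\|_2^2+2\int\langle\tilde E,[\tilde B\times a]\rangle
\le c\|a\|_\infty^2\|\tilde B\|_2^2,
\]
and \eqref{coreen} follows from \eqref{tailbd}. If $a_1\in L^2$ then
$m(t)\le Ct^{-3/2}$ and $\|a\|_2^2\le2\|a_1\|_2^2$. Thus
$\int\|a\|_4^4dt\le c\|a_1\|_2^2$, and then $\int\|\n a\|_2^2dt\le c\|a_1\|_2^2$ by
\eqref{scalar}. Finally \eqref{Bexp} gives
\begin{equation}\label{BBt}
|B-\tilde B|\le c(|\n a|+|a|^2).
\end{equation}
This proves \eqref{tailL2}.
\end{proof}

\subsection{The core.}

\begin{notation}\label{notsplit}
Let $\chi\in C_c^\infty(\R^3)$ take values in $[0,1]$ and equal one near the origin. A
\emph{standard splitting} of a smooth solution is the splitting of Proposition
\ref{propsplit} with $a_1=(1-\chi(\cdot/R))A(1)$ and $R$ so large that
$\|a_1\|_*<\varepsilon_0$. Such $R$ exist, because $\|a_1\|_*\to0$ as $R\to\infty$ by
dominated convergence. The core then starts in $C_c^\infty$. If $A(1)\in C_c^\infty$ we
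always take $a_1=0$, so that $a=0$.
\end{notation}

\begin{lemma}\label{lemgauss}
Suppose that $\tilde A(1)$ is supported in $\{|x|\le R\}$, and that for $1\le t\le T$ and
$j\le k+2$,
\begin{equation}\label{scalebd}
t^{1+j/2}|\tilde\n^j\tilde B|+t^{(1+j)/2}|\tilde\n^ja|\le M .
\end{equation}
Then $t^{1+k/2}|\tilde\n^k\tilde B|\le C(k,M,R)\,e^{-\frac34f(x/\sqrt t)}$ for
$1\le t\le T$.
\end{lemma}

\begin{proof}
Taking the curl of \eqref{coreeq} gives
\[
\tilde B'=\tilde\n^2\tilde B+\tilde B*\tilde B+a*\tilde\n\tilde B+\tilde\n a*\tilde B .
\]
Every term contains $\tilde B$. Let $\psi=(t^{1+j/2}\tilde\n^j\tilde B)_{j\le k}$.
Commuting derivatives and using \eqref{scalebd}, we find
$|\psi'-\tilde\n^2\psi|\le C(t^{-1}|\psi|+t^{-1/2}|\tilde\n\psi|)$. Put $w=|\psi|^p$ with
$p=6/5$. By Kato's inequality, in the weak sense,
\begin{align*}
(\p_t-\Delta)w&\le p|\psi|^{p-2}
\big(Ct^{-1}|\psi|^2+Ct^{-1/2}|\psi||\tilde\n\psi|-(p-1)|\tilde\n\psi|^2\big)\\
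&\le C_1t^{-1}w .
\end{align*}
For $0<\alpha<1$ and $f=f(x/\sqrt t)$ one has
\begin{equation}\label{barrier}
t(\p_t-\Delta)e^{-\alpha f}=\big(\tfrac32\alpha+\alpha(1-\alpha)f\big)e^{-\alpha f}.
\end{equation}
Take $\alpha=9/10$. Then $e^{-\alpha f}$ is a supersolution in the region $\{f\ge f_0\}$,
where $f_0=\max(12C_1,R^2)$. The function $w$ is bounded, and it vanishes in this region
at $t=1$. The maximum principle gives $w\le Ce^{-\alpha f}$. Since $\alpha/p=3/4$, the
lemma follows.
\end{proof}

We now pass to the similarity variables $\tau=\log t$ and $y=x/\sqrt t$. By
\eqref{coreeq} and \eqref{lie}, the rescaled core $t^{1/2}\tilde A(t,t^{1/2}y)$ has
$\tau$-derivative $V-2[B\times t^{1/2}a]+\n\eta$ for a smooth function $\eta$. Remove the
last term by \eqref{remove}, with $g=1$ at $\tau=0$. Denote the resulting core by
$Z(\tau)$ and the correspondingly rescaled and conjugated tail by $b(\tau)$. Then
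$Z(0)=\tilde A(1)$, the sum $Z(\tau)+b(\tau)$ is gauge equivalent to $\hat A_t$, and
\begin{equation}\label{Zeq}
\p_\tau Z=V(Z)-2[B(Z)\times b],\qquad
\int_0^\infty\|b\|_\infty^2d\tau=\int_1^\infty\|a\|_\infty^2dt\le c .
\end{equation}

\begin{lemma}\label{lement}
For a standard splitting,
\begin{equation}\label{entineq}
\frac d{d\tau}\W(Z)\le-\frac12\|V(Z)\|_f^2+c\|b\|_\infty^2\,\W(Z).
\end{equation}
Consequently $\ell:=\lim_{\tau\to\infty}\W(Z(\tau))$ exists,
$\int_0^\infty\|V(Z)\|_f^2d\tau<\infty$, and
\begin{equation}\label{almostmono}
\W(Z(\tau))\le c\,\W(Z(s))\qquad\text{for }\tau\ge s .
\end{equation}
If $a=0$ then $\W(Z(\tau))$ is nonincreasing.
\end{lemma}

\begin{proof}
On each bounded time interval \eqref{scalebd} holds for some $M$. Lemma \ref{lemgauss}
then justifies the integration by parts in $\frac d{d\tau}\W(Z)=-(V,\p_\tau Z)_f$. Since
$\|[B\times b]\|_f^2\le c\|b\|_\infty^2\W$, we get \eqref{entineq}. The rest follows from
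Gronwall's inequality and \eqref{Zeq}.
\end{proof}

\section{Inequalities for the entropy}

\subsection{Weighted Sobolev inequalities.}

Let $H_{k,f}$ be the space of fields with derivatives up to order $k$ in $L^2_f$, with
norm $\|\cdot\|_{k,f}$. Multiplication by $e^{f/2}$ transforms
$H_0:=-\Delta-\frac12y\cdot\p$ into the harmonic oscillator $-\Delta+|y|^2/16+3/4$. This
gives the following facts, for which see \cite{EK}. The operator $H_0$ is an isomorphism
from $H_{2,f}$ onto $L^2_f$. The inclusion $H_{1,f}\subset L^2_f$ is compact. Also
\begin{equation}\label{wsob}
\big\||y|v\big\|_f+\|e^{f/2}v\|_6\le c\|v\|_{1,f},\qquad
\|e^{f/2}v\|_\infty^2\le c\|v\|_{1,f}\|v\|_{2,f}.
\end{equation}
In particular $\W$ is a continuous polynomial on $H_{1,f}$.

Let $A$ be a smooth connection which is bounded, together with its derivatives. Put
$\dv_fv=\dv v+\frac12y\cdot v$ and
\begin{align*}
H_Av&=-\n^2v-\tfrac12y\cdot\n v-\tfrac12v+2[B\times v],\\
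Q_A(v)&=\|\n v\|_f^2-\tfrac12\|v\|_f^2+2(v,[B\times v])_f .
\end{align*}
The operator $H_A$ is self-adjoint on $H_{2,f}$, with quadratic form $Q_A$. By
\eqref{wsob}, $H_A-H_0$ is bounded from $H_{1,f}$ to $L^2_f$. From \eqref{Bexp},
\eqref{Eexp} and $y\times\curl v=\n(y\cdot v)-v-y\cdot\n v$ we obtain
\begin{equation}\label{Vexp}
V(A+v)=V(A)-H_Av-\n\dv_fv+v*\n v+y*v*v+v*v*v .
\end{equation}
If $\W(A)$ and $\|V(A)\|_f$ are finite, it follows that for $\|v\|_{1,f}\le1$,
\begin{equation}\label{Wexp}
\W(A+v)=\W(A)-(V(A),v)_f+\tfrac12Q_A(v)-\tfrac12\|\dv_fv\|_f^2+O(\|v\|_{1,f}^3).
\end{equation}

\subsection{Compactness.}

For a sequence $M=(M_j)_{j\ge0}$ let $\K_M$ be the set of smooth connections with
$|\n^jB|\le M_je^{-3f/4}$ for all $j$.

\begin{lemma}\label{lemcpt}
There is a sequence $M'$ such that each $A\in\K_M$ is gauge equivalent to an element of
\[
\K'=\{A\in\K_M:\ |\p^jA|\le M_j'e^{-2f/3}\text{ for all }j\}.
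\]
The set $\K'$ is compact in $H_{k,f}$ for every $k$.
\end{lemma}

\begin{proof}
Put $A$ in the radial gauge by a gauge function equal to $1$ at the origin. Then
$A(y)=\int_0^1s\,B(sy)\times y\,ds$. By induction on $j$, the derivatives $\p^jA$ grow at
most polynomially, and $|\p^jB|\le C(1+|y|)^Ce^{-3f/4}$. Let $\alpha(\rho)$ be the
pullback of $A$ to $S^2$ by $\theta\mapsto\rho\theta$. Then $\alpha(0)=0$ and
$\p_\rho\alpha=\rho\,B(\rho\theta)\times\theta$. Hence $\alpha(\rho)$ converges to a
limit $\alpha_\infty$ in every $C^j(S^2)$, with error at most $Ce^{-0.7f}$. The curvature
of $\alpha(\rho)$ is at most $\rho^2|B|$, so $\alpha_\infty$ is flat. Fix a base point
$\theta_0$. There is then a unique smooth map $\Gamma=\Gamma(A):S^2\to K$ with
\begin{equation}\label{Gamma}
\alpha_\infty=\Gamma^{-1}d\Gamma,\qquad\Gamma(\theta_0)=1,\qquad
|d\Gamma(\theta)|\le\int_0^\infty\rho\,|B(\rho\theta)|\,d\rho .
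\end{equation}

The maps $\Gamma(A)$, $A\in\K_M$, are bounded in every $C^j$. By the Arzel\`a-Ascoli
theorem each of them is uniformly close to one of finitely many smooth maps $\Gamma_i$,
so that $\Gamma=\Gamma_i\exp\xi$ with $\xi$ bounded in every $C^j$. Since $\pi_2(K)=0$,
each $\Gamma_i$ extends to a smooth map on $\R^3$ that is homogeneous of degree zero for
$|y|\ge1$. Extending $\xi$ by a radial cutoff, we get such an extension of $\Gamma$ with
uniform bounds. The gauge transformation by its inverse takes $A$ into $\K'$. The
compactness follows from the Arzel\`a-Ascoli theorem, because $e^{-4f/3}e^f$ is
integrable.
\end{proof}

\begin{lemma}\label{lemexp}
For each $\ell_0$ there is $M$ such that $\K_M$ contains every expander of entropy at
most $\ell_0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemreg} to the self-similar solution at $t=1$, with $r=1/2$. This gives
$|\n^jB|\le C(j,\ell_0)e^{-f/4}$. The function $w$ in the proof of Lemma \ref{lemgauss},
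with $a=0$, now depends only on $y$ and is $O(e^{-0.3f})$. By \eqref{barrier}, both
$e^{-0.9f}$ and $e^{-f/4}$ are strict supersolutions in a region $\{f\ge f_0\}$. Choose
$C$ so that $w\le Ce^{-0.9f}$ on $\{f\le f_0\}$. For $\varepsilon>0$ the quotient
$w/(Ce^{-0.9f}+\varepsilon e^{-f/4})$ tends to zero at infinity and has no positive
maximum in $\{f>f_0\}$. It is therefore at most one. Let $\varepsilon\downarrow0$.
\end{proof}

\subsection{The {\L}ojasiewicz inequality.}

We use the following form of Simon's inequality \cite[Theorem 1]{FM}. Let $F$ be an
analytic function on a real Hilbert space $X$ with $dF(0)=0$, and suppose that its
Hessian at $0$ is a Fredholm operator of index zero from $X$ to $X^*$. Then
$|F(v)-F(0)|^{1-\theta}\le C\|dF(v)\|_{X^*}$ near $0$, for some $\theta\in(0,1/2)$.

\begin{proposition}\label{proploj}
The entropies of the expanders in $\K_M$ form a finite set $\Lambda_M$. There are
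$\theta\in(0,1/2)$ and $C$ such that
\begin{equation}\label{loj}
\dist(\W(A),\Lambda_M)^{1-\theta}\le C\|V(A)\|_f\qquad\text{for all }A\in\K_M .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lemcpt} we may work in $\K'$. Let $\bar A\in\K'$ be an expander, and let
$X=\{v\in H_{1,f}:\dv_fv=0\}$, with the divergence taken at $\bar A$. By \eqref{Wexp} the
Hessian of $v\mapsto\W(\bar A+v)$ on $X$ is $Q_{\bar A}$. This differs from
$\|v\|_{1,f}^2$ by a compact form, so Simon's inequality applies. It gives
\begin{equation}\label{lojloc}
|\W(A)-\W(\bar A)|^{1-\theta}\le C\|V(A)\|_f
\end{equation}
when $A-\bar A$ is a small element of $X$.

By \eqref{wsob} the map
$(\omega,v)\mapsto\dv_f\big((\bar A+v)^{\exp\omega}-\bar A\big)$ is smooth from
$H_{2,f}\times H_{1,f}$ to $L^2_f$. Its derivative in $\omega$ at zero is $\dv_f\n$, a
compact perturbation of $-H_0$. This operator is injective, because a parallel section
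has constant length and so is not in $L^2_f$ unless it is zero. Hence it is invertible.
By the implicit function theorem, every connection close to $\bar A$ in $H_{1,f}$ is
gauge equivalent to $\bar A+v$ with $v$ small in $X$. Both sides of \eqref{lojloc} are
gauge invariant. So \eqref{lojloc} holds in a neighborhood of $\bar A$ in $\K'$, and all
expanders in that neighborhood have the same entropy.

The expanders in $\K'$ form a compact set. Cover it by finitely many such neighborhoods
and take the least of their exponents. On the compact complement of their union,
$\|V\|_f$ is bounded away from zero and $\W$ is bounded. This proves both assertions.
\end{proof}

\subsection{Instability of expanders.}

\begin{lemma}\label{lemunst}
Let $\bar A$ be a nonflat expander which is bounded together with its derivatives, and
let $B$ be its curvature. Then
\[
Q_{\bar A}(B)=-\big\|\n B+\tfrac12\,y\otimes B\big\|_f^2<0 .
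\]
\end{lemma}

\begin{proof}
Lemma \ref{lemexp} justifies the integrations by parts. Since $\dv B=0$ we have
$\curl(y\times B)=-2B-y\cdot\n B$. The curl of the equation $V=0$ is therefore
\[
\n^2B+\tfrac12y\cdot\n B+B=[B\times B].
\]
Hence $(B,[B\times B])_f=\|B\|_f^2-\|\n B\|_f^2$, and
\[
Q_{\bar A}(B)=\tfrac32\|B\|_f^2-\|\n B\|_f^2 .
\]
Put $T=\n B+\frac12y\otimes B=e^{-f}\n(e^fB)$. Integration by parts gives
\[
(\n B,y\otimes B)_f=-\tfrac32\|B\|_f^2-\tfrac14\big\||y|B\big\|_f^2,
\]
so that $\|T\|_f^2=\|\n B\|_f^2-\frac32\|B\|_f^2$. This is the stated identity. If $T=0$
then its trace $\frac12y\cdot B$ vanishes. Letting $y\to0$ along rays gives $B(0)=0$.
But $e^fB$ is parallel when $T=0$, and so $B=0$.
\end{proof}

\section{Long time behavior}

In the first two subsections $A$ is a smooth solution with a standard splitting, and $Z$,
$b$ and $\ell$ are as in Lemma \ref{lement}.

\subsection{Uniform bounds.}

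\begin{proposition}\label{propbd}
For every $k$ we have $\|\n^kB(t)\|_\infty\le C_kt^{-1-k/2}$ and
$\|\n^kb(\tau)\|_\infty\to0$. There is $M$ such that $Z(\tau)\in\K_M$ for all $\tau$, and
$\|V(Z(\tau))\|_f\to0$. If $A(1)\in L^2$ then $\|\n^kb\|_\infty\le C_ke^{-\tau/4}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lement}, $\|\tilde B(t)\|_2^2\le2t^{-1/2}\W(Z)\le Ct^{-1/2}$. By
\eqref{tailbd}, $|a|^2\le C/t$. Let $t\ge2$ and $r=\sqrt t/2$, and let $P_r$ have top
time $t$ and any center. Integrating \eqref{scalar} against a cutoff gives
$\int_{P_r}(|\n a|^2+|a|^4)\le Cr$. By \eqref{BBt}, $\int_{P_r}|B|^2\le Cr$. Lemma
\ref{lemreg} now gives the bounds on $\n^kB$. For $t\le2$ they hold because the solution
is smooth.

These bounds include $E=-\curl B$ and its derivatives. So on $P_r$, for $t\ge4$, the
gauge which is radial at the top time makes $A$ and its derivatives bounded in the scale
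invariant sense. The interior estimates for \eqref{taileq} in that gauge give
\[
\|\n^ka(t)\|_\infty\le C_kt^{-k/2}\sup_{t/2\le s\le t}\|a(s)\|_\infty .
\]
The same then holds with $\tilde\n$ in place of $\n$. The assertions about $b$ follow
from \eqref{tailbd} and \eqref{tailL2}. By \eqref{Bexp}, the bounds \eqref{scalebd} hold
for all time. Lemma \ref{lemgauss} then shows that $Z(\tau)\in\K_M$.

By \eqref{Zeq} and \eqref{Vexp}, the Gaussian bounds make $V(Z)$ and $\p_\tau V(Z)$
bounded in $L^2_f$. Thus $\|V(Z)\|_f^2$ is uniformly continuous. It is integrable, so it
tends to zero.
\end{proof}

\subsection{Convergence of the core.}

\begin{proposition}\label{propconv}
If $A(1)\in L^2$ then $\int_0^\infty\|\p^k\p_\tau Z\|_\infty d\tau<\infty$ for every $k$.
Hence $Z(\tau)$ converges uniformly, with all derivatives. The limit is an expander of
entropy $\ell$.
\end{proposition}

\begin{proof}
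Write $V=V(Z(\tau))$. By Propositions \ref{proploj} and \ref{propbd} we have
$\ell\in\Lambda_M$, and $|\W(Z)-\ell|^{1-\theta}\le C\|V\|_f$ for large $\tau$. Put
\[
h(\tau)=\int_\tau^\infty\big(\|V\|_f^2+e^{-s/2}\big)ds .
\]
Integrating \eqref{entineq} gives $h\le2|\W(Z)-\ell|+Ce^{-\tau/2}$. Therefore
$h^{2-2\theta}\le-Ch'$ for large $\tau$. It follows that $h\le C\tau^{-1-\gamma}$, where
$\gamma=2\theta/(1-2\theta)>0$.

All covariant derivatives of $V$ are bounded in $L^2$. Interpolation, together with the
inequalities of Kato and Sobolev, gives $\|\n^kV\|_\infty\le C\|V\|_f^{1-\eta}$ for any
$k$ and any $\eta\in(0,1)$. By H\"older's inequality,
\[
\int_T^{2T}\|\n^kV\|_\infty d\tau\le CT^{(1+\eta)/2}h(T)^{(1-\eta)/2}
\le CT^{\eta-\gamma(1-\eta)/2}.
\]
For small $\eta$ this is summable over dyadic $T$. The other term in \eqref{Zeq} decays
exponentially. So $\|\n^k\p_\tau Z\|_\infty$ is integrable for every $k$.

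An ordinary derivative of order $k$ differs from the covariant one by terms that involve
only derivatives of $Z$ of order less than $k$. Since $Z(0)\in C_c^\infty$, induction on
$k$ gives the first assertion. The last follows from $Z(\tau)\in\K_M$ by dominated
convergence.
\end{proof}

\subsection{Finite action.}

\begin{lemma}\label{lemact}
There is $\varepsilon_1>0$ such that a smooth solution on $[t_1,\infty)$ with
$\|A(t_1)\|_*\le\varepsilon_1$ satisfies
\[
\int_{t_1}^\infty(t-t_1)^{-1/2}\|B\|_2^2\,dt\le c\|A(t_1)\|_{\dot H_{1/2}}^2 .
\]
If also $A(t_1)\in L^2$ then $\int_{t_1}^\infty\|B\|_2^2\,dt\le c\|A(t_1)\|_2^2$.
\end{lemma}

\begin{proof}
We may take $t_1=1$. For $T>0$ write $A(1)=A^<+A^>$, using a smooth Fourier cutoff at
frequency $T^{-1/2}$. Both parts have $\|\cdot\|_*\le c\varepsilon_1$, which is at most
$\varepsilon_0$ if $\varepsilon_1$ is small. Also
\[
\|B(A^<)\|_2\le c\|\p A^<\|_2+c\|A^<\|_3\|A^<\|_6\le c\|\p A^<\|_2 .
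\]
Apply Proposition \ref{propsplit} with $a_1=A^>$. By \eqref{coreen}, \eqref{tailL2} and
the monotonicity of $\|B\|_2$,
\[
T\|B(1+T)\|_2^2\le\int_1^{1+T}\|B\|_2^2\,dt\le c\big(T\|\p A^<\|_2^2+\|A^>\|_2^2\big).
\]
Multiply by $T^{-3/2}$ and integrate over $T>0$. By Plancherel's theorem each term on the
right gives at most $c\|A(1)\|_{\dot H_{1/2}}^2$. For the second assertion take
$a_1=A(1)$. Then $\tilde B=0$ by \eqref{coreen}, and \eqref{tailL2} applies.
\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

\begin{remark}(Strategy.)
By Theorem \ref{known} it is enough to treat smooth solutions. Parts (a), (b) and (c) are
read off from the last section. For density in (d), and for the unboundedness in (e), we
need only compactly supported data. For such data there is no tail, and \eqref{Zeq} is
the gradient flow of $\W$.
\end{remark}

The first assertion of (e) is already proved, by Lemma \ref{lemexp} and Proposition
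\ref{proploj}. In particular there is $\ell_1>0$ such that
$\Lambda\cap(0,\ell_1)$ is empty.

\subsection{The limits.}

\begin{proof}[Proof of \textup{(a)}]
Let $\tau_n=\log t_n$. By Proposition \ref{propbd} and Lemma \ref{lemcpt}, a subsequence
of $Z(\tau_n)$ converges in $\K'$ after gauge transformations. The limit has $V=0$ and
$\W=\ell$. In these gauges $b(\tau_n)\to0$ uniformly, with all derivatives. Since $Z+b$
is gauge equivalent to $\hat A_t$, this proves (a). It also shows that $\ell$ does not
depend on the splitting.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
If the integral is finite then $\|B(\hat A_{t_n})\|_2^2=t_n^{1/2}\|B(t_n)\|_2^2\to0$
along some sequence $t_n\to\infty$. By (a), $\ell=0$.

Conversely, suppose that $\ell=0$. By \eqref{tailbd} we can choose a standard splitting
for which $\sup_t\|a(t)\|_*$ is as small as we please. Along a sequence, gauge transforms
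of $Z(\tau_n)$ converge in $\K'$ to a flat connection $h^{-1}dh$. After a further
transformation by $h^{-1}$ they converge to zero in every $H_{k,f}$. Hence there are a
time $t_1$ and a smooth $g$ such that $\tilde A(t_1)^g\in H_\infty$ and
\[
A(t_1)^g=\tilde A(t_1)^g+g^{-1}a(t_1)g
\]
has $\|A(t_1)^g\|_*\le\varepsilon_1$.

We have $\tilde A(t_1)\in H_\infty$, because $\tilde A(1)\in C_c^\infty$ and both $A$ and
$a$ change by elements of $H_\infty$. The identity $dg=g\tilde A^g-\tilde Ag$ then shows
that $dg\in H_\infty$. Conjugation by $g$ is therefore bounded on $L^2$ and on
$\dot H_1$, hence on $\dot H_{1/2}$, and it preserves $\A$. So $A^g$ is a smooth solution
on $[t_1,\infty)$, and Lemma \ref{lemact} shows that the integral is finite.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Propositions \ref{propbd} and \ref{propconv} show that $Z+b$ converges to an expander
$\bar A$, uniformly with all derivatives. By dominated convergence,
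\[
t^{1/2}\|\tilde B(t)\|_2^2=\|B(Z)\|_2^2\to\|B(\bar A)\|_2^2 .
\]
Fix $\delta>0$. By \eqref{tailL2} the mean of $s^{1/2}\|B(s)-\tilde B(s)\|_2^2$ over
$[t,(1+\delta)t]$ tends to zero. So the mean of $s^{1/2}\|B(s)\|_2^2$ over this interval
tends to $\|B(\bar A)\|_2^2$. Since $\|B\|_2$ is nonincreasing and $\delta$ is arbitrary,
(c) follows.
\end{proof}

\subsection{Generic data.}

\begin{proposition}\label{proplower}
Let $A_1\in C_c^\infty$ and suppose that $\ell=\ell(A_1)>0$. Then there is
$v_0\in C_c^\infty$ such that $\ell(A_1+sv_0)<\ell$ for all small $s\ne0$.
\end{proposition}

\begin{proof}
Here $b=0$ and $\p_\tau Z=V$. By Proposition \ref{propconv}, $Z(\tau)$ is bounded in every
$C^k$, it converges to a nonflat expander, and $\|V\|_{C^1}$ is integrable in $\tau$.
Write $H=H_{Z(\tau)}$ and $Q=Q_{Z(\tau)}$. By \eqref{wsob}, uniformly in $\tau$,
\begin{equation}\label{Hbd}
\|(H-H_0)v\|_f\le C\|v\|_{1,f},\qquad\|(\p_\tau H)v\|_f\le C\|V\|_{C^1}\|v\|_{1,f}.
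\end{equation}
By Lemma \ref{lemunst} there are $\mu>0$ and $\psi\in C_c^\infty$ with
$Q(\psi)<-3\mu\|\psi\|_f^2$ for all large $\tau$.

\emph{Step 1. The perturbed flow.} Consider the equation
\begin{equation}\label{pert}
\p_\tau v=V(Z+v)-V(Z)+\n^{Z+v}\dv_fv=-Hv+N(v),
\end{equation}
where the divergence is taken at $Z$. By \eqref{Vexp} and \eqref{wsob}, for
$\|v\|_{1,f}\le1$,
\begin{equation}\label{Nbd}
\|N(v)\|_f\le C\|v\|_{1,f}^{3/2}\|v\|_{2,f}^{1/2},\qquad
|(N(v),v)_f|\le C\|v\|_{1,f}^3 .
\end{equation}
Thus \eqref{pert} is a subcritical semilinear parabolic equation in $H_{1,f}$. Its
solutions depend differentiably on the data and continue as long as they stay bounded in
$H_{1,f}$. If $v(0)\in C_c^\infty$ they lie in every $H_{k,f}$. Undo the rescaling of
$Z+v$ and apply \eqref{remove}. The result is the smooth solution with initial value
$A_1+v(0)$. Since the entropy of that solution is nonincreasing,
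\begin{equation}\label{upper}
\ell(A_1+v(0))\le\W(Z(\tau)+v(\tau))
\end{equation}
whenever $v(\tau)$ is defined.

\emph{Step 2. Reaching an unstable direction.} Let $U(\tau,s)$ be the propagator of
$\p_\tau v=-Hv$, and fix $\tau_1>0$. We claim that $U(\tau_1,0)C_c^\infty$ is dense in
$H_{1,f}$. Suppose first that $\xi\in L^2_f$ is orthogonal to this set. Then
$w(s)=U(\tau_1,\tau_1-s)^*\xi$ vanishes at $s=\tau_1$, and
$\|w'+H_0w\|_f\le C\|w\|_{1,f}$ by \eqref{Hbd}. By the backward uniqueness theorem for
this inequality \cite{BT}, $w=0$, and so $\xi=0$. This gives density in $L^2_f$, for
every $\tau_1$. The operator $U(\tau_1,\tau_1-s)$ is bounded from $L^2_f$ to $H_{1,f}$.
So the $H_{1,f}$ closure of $U(\tau_1,0)C_c^\infty$ contains $U(\tau_1,\tau_1-s)\xi$ for
every $\xi\in H_{1,f}$. Letting $s\downarrow0$ proves the claim.

Put $q=Q(v)/\|v\|_f^2$. For any large $\tau_1$ choose $v_0\in C_c^\infty$ with
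$U(\tau_1,0)v_0$ close to $\psi$ in $H_{1,f}$. The solution of \eqref{pert} with
$v(0)=sv_0$ satisfies $v(\tau_1)=sU(\tau_1,0)v_0+o(s)$ in $H_{1,f}$. So for small
$s\ne0$ we have $q(\tau_1)<-3\mu$, and $\|v(\tau_1)\|_f$ is positive and as small as we
please.

\emph{Step 3. Growth.} Let $\beta>0$ be small, and consider the times after $\tau_1$
during which $q\le-2\mu$ and $\|v\|_f\le\beta$. At such times \eqref{Hbd} gives
\[
|q|\le C,\qquad\|v\|_{1,f}\le C\|v\|_f,\qquad
\|v\|_{2,f}\le C\big(\|(H-q)v\|_f+\|v\|_f\big).
\]
By \eqref{Nbd} we then have $\|N\|_f\le C\|v\|_f(\|(H-q)v\|_f+\|v\|_f)$, and
\[
\frac12\frac d{d\tau}\|v\|_f^2\ge(2\mu-C\beta)\|v\|_f^2\ge\mu\|v\|_f^2 .
\]
In particular $\int\|v\|_f^2d\tau\le\beta^2/2\mu$ over these times. Moreover
\begin{align*}
\|v\|_f^2\,\frac{dq}{d\tau}
&=-2\|(H-q)v\|_f^2+2((H-q)v,N)_f+((\p_\tau H)v,v)_f\\
&\le C\|v\|_f^4+C\|V\|_{C^1}\|v\|_f^2 .
\end{align*}
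The constants do not depend on $\tau_1$. So $q$ increases by at most
$C\beta^2+C\int_{\tau_1}^\infty\|V\|_{C^1}d\tau$. This is less than $\mu$ if $\beta$ is
small and $\tau_1$ is large. The inequality $q\le-2\mu$ therefore persists until a time
$\tau_2>\tau_1$ at which $\|v\|_f=\beta$. At that time \eqref{Wexp} gives
\[
\W(Z+v)\le\W(Z(\tau_2))+\beta\|V(Z(\tau_2))\|_f-\mu\beta^2+C\beta^3 .
\]
Fix $\beta$ so that also $C\beta\le\mu/2$. Since $\W(Z)\to\ell$ and $\|V\|_f\to0$, we can
then fix $\tau_1$ so large that the right side is less than $\ell$. Choose $v_0$ for this
$\tau_1$ and apply \eqref{upper}.
\end{proof}

\begin{proof}[Proof of \textup{(d)}]
The space $C_c^\infty$ is dense in $\dot H_{1/2}$ and in $H_{1/2}$. Starting from any of
its elements, apply Proposition \ref{proplower} repeatedly, with small perturbations.
Since $\Lambda$ is finite below the initial value of $\ell$, we reach $\ell=0$ after
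finitely many steps. This proves density.

For openness it suffices, by Theorem \ref{known}, to work in $\A$. Suppose that $\ell=0$
for a given $A(1)$. Fix a standard splitting and a time $s$ with $c\,\W(Z(s))<\ell_1$,
where $c$ is the constant in \eqref{almostmono}. The same cutoff gives a standard
splitting for all nearby data. On $[1,e^s]$ the pair $(A,a)$ depends continuously on the
data in every $C^k$, and Lemma \ref{lemgauss} gives a uniform Gaussian bound. So
$\W(Z(s))$ depends continuously on the data. By \eqref{almostmono}, nearby data have
$\ell<\ell_1$, and hence $\ell=0$.
\end{proof}

\subsection{Exceptional data.}

\begin{proof}[Proof of \textup{(e)}]
It remains to show that $\ell$ is unbounded on $C_c^\infty$. If $K$ is not abelian then
$\kf$ contains a copy of $\mathfrak{su}(2)$, and the flow preserves connections with
values in it. So we may take $K=SU(2)=S^3$. Suppose that $\ell\le\ell_0$ on $C_c^\infty$.

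Let $\Omega$ be the space of continuous maps $\gamma:S^2\to S^3$ with
$\gamma(\theta_0)=1$. We claim that there is a number $L$ such that every continuous map
$p\mapsto\gamma_p$ from a finite complex $\Pi$ into $\Omega$ is homotopic to one whose
values are $L$-Lipschitz.

After smoothing we may assume that $p\mapsto\gamma_p$ is continuous into
$C^\infty(S^2,S^3)$. Let $\phi(\rho)$ be smooth, equal to zero near $\rho=0$ and to one
for $\rho\ge1$. Put
\[
A_p=\phi(|y|)\,\gamma_p^{-1}d\gamma_p ,
\]
where $\gamma_p$ is extended homogeneously. This connection is in the radial gauge, and
$\Gamma(A_p)=\gamma_p$ in the notation of \eqref{Gamma}. Since $\pi_2(S^3)=0$, there are
smooth $g_p$, locally continuous in $p$, with $g_p(0)=1$ and $g_p=\gamma_p^{-1}$ for
$|y|\ge1$. Then $A_p^{g_p}\in C_c^\infty$. Let $\hat A_{p,t}$ be the rescaled solution
with this value at $t=1$.

Two choices of $g_p$ differ by a gauge function that equals $1$ at the origin and outside
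a compact set. Such a gauge transformation commutes with the flow and does not change
$\Gamma$ or $\W$. So $\Gamma(\hat A_{p,t})$ and $\W(\hat A_{p,t})$ are well defined on
$\Pi\times[1,\infty)$. They are continuous, by Theorem \ref{known} and Lemma
\ref{lemgauss}, and $\Gamma(\hat A_{p,1})=\gamma_p$.

For each $p$ the entropy decreases to a limit which is at most $\ell_0$. By the
compactness of $\Pi$ there is a time $t_1$ such that $\W(\hat A_{p,t})<\ell_0+1$ for all
$p$ and all $t\ge t_1$. Lemma \ref{lemreg} then gives
$|B(\hat A_{p,2t_1})|\le C(\ell_0)e^{-f/4}$. By \eqref{Gamma}, the map
$\Gamma(\hat A_{p,2t_1})$ is $L$-Lipschitz, with $L$ depending only on $\ell_0$. The flow
from $t=1$ to $t=2t_1$ is the required homotopy. This proves the claim.

Triangulate $S^2$ by simplices of diameter less than $1/(10L)$, with $\theta_0$ among the
vertices. Let $n$ be the number of other vertices. Given values in $S^3\subset\R^4$ at
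these vertices, interpolate affinely and normalize. This defines a continuous map into
$\Omega$ from the open set $O\subset(S^3)^n$ on which the values at adjacent vertices are
less than $1/2$ apart. An $L$-Lipschitz map is joined to its own interpolant by a
normalized straight line. By the claim, every map from a finite complex into $\Omega$
therefore factors through $O$ up to homotopy. Hence $H_j(\Omega;\mathbb F_2)=0$ for
$j>3n$.

But $\Omega$ is the double loop space of $S^3$. Its homology with coefficients in
$\mathbb F_2$ is a polynomial algebra on generators of degrees $1,3,7,\dots$, by
\cite{KA}, and so is nonzero in every degree. This contradiction completes the proof of
Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\ell>0$ then (ii) holds by part (c) of the theorem. Suppose that $\ell=0$. In the
proof of (b) we now have $A(t_1)^g\in L^2$. Lemma \ref{lemact} gives
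$\int_1^\infty\|B\|_2^2dt<\infty$, and so $\|B(t)\|_2^2\le C/t$. Lemma \ref{lemreg}, with
$r=\sqrt t/2$, gives
\[
|E(x,t)|^2\le Ct^{-7/2}\int_{P_r}|B|^2 .
\]
Hence $\|E\|_\infty\le Ct^{-7/4}$ and, on integrating in $x$, $\|E\|_2\le Ct^{-1}$.
It follows that $\|E\|_3\le Ct^{-5/4}$. So $A(t)$ converges in $L^3$ and uniformly. The
covariant derivatives of $E$ are integrable in time in the same way, so the derivatives
of $A(t)$ converge too, and the limit is flat. The last two assertions are parts (d) and
(e).
\end{proof}

\begin{remark}(What is not proved.)
For initial values in $\dot H_{1/2}$ that are not square integrable, we have shown that
the entropy of the limit is unique, but not that the limit itself is unique. In that case
the forcing term in \eqref{Zeq} is known only to be square integrable in $\tau$, and it
might move the core along a family of expanders, such as the rotations of one of them.
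For initial values in $L^3$ the first bound in \eqref{tailbd} can fail, and we do not
know whether the entropy of the core stays bounded. Finally, the proof of (e) does not
exhibit the expanders. We have not determined the least positive element of $\Lambda$.
\end{remark}

\end{document}
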